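# The least degree of a point on $X(N)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The CM points on the modular curves $X(N)$ and $X_0(N,N)$ are completely understood, and their least degrees are $N^{2+o(1)}$ and $N^{1+o(1)}$. We show that no other noncuspidal point does better. That is, if an elliptic curve over a number field $F$ has all of its $N$-torsion rational, then $[F:\mathbb Q]\gg_\epsilon N^{2-\epsilon}$. The exponent is optimal; the Weil pairing gives the exponent $1$. The proof compares Kato's finiteness theorem with a Mumford inequality for the Hecke translates of a Galois orbit.

## 1. Introduction

### 1.1. Main Results

Clark [Cl22] and Clark–Saia [CS22] determined the degrees of the CM points on the curves $X_1(M,N)$, and with them the torsion subgroups of CM elliptic curves over number fields. One expects CM points to be, or nearly to be, the noncuspidal points of least degree. We prove this for $X(N)=X_1(N,N)$.

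**Theorem 1.1.** *For each $\epsilon>0$ there is $c_\epsilon>0$ with the following property. If $F$ is a number field and $E_{/F}$ is an elliptic curve with $E[N]\subseteq E(F)$, then*
$$[F:\mathbb Q]\ge c_\epsilon N^{2-\epsilon}.$$

The curve $y^2=x^3+1$ acquires full $N$-torsion over a field of degree at most $2N^2$, so the exponent cannot be raised.

**Theorem 1.2.** *Let $E_{/F}$ be an elliptic curve over a number field of degree $d$.*

*a) The least degree of a noncuspidal closed point is $N^{2+o(1)}$ on $X(N)_{/\mathbb Q}$ and $N^{1+o(1)}$ on $X_0(N,N)_{/\mathbb Q}$.*

*b) For all $N$ we have $[F(E[N]):F]\gg_\epsilon N^{2-\epsilon}/d$.*

*c) If $F(E[N])=F(\zeta_N)$, then $N\ll_\epsilon d^{1+\epsilon}$. The exponent $1$ is optimal.*

### 1.2. Review of earlier work

The Weil pairing gives $[F:\mathbb Q]\ge\varphi(N)$ in Theorem 1.1. Merel [Me01] and Merel–Stein [MS01] studied whether equality can hold for prime $N$. We know of no published bound of the form $N^{1+c}$ with $c>0$. The bounds of Merel [Me96] and Parent [Pa99] for torsion are exponential in the degree; see [Ya26] for a new proof of Merel's theorem. (A polynomial bound is announced in the preprint [Wa17], which we do not use.) Cyclotomic division fields were classified over $\mathbb Q$ in [GL16], and their prime levels were bounded over each fixed $F$ in [AG25].

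Bounds of the expected size are known for integral $j$-invariant [HS99]. We will use two further results of this kind, in which $d=[F:\mathbb Q]$ and the constants are absolute.

- (Clark–Pollack [CP15]) If $E$ has CM and $d\ge3$, then $\#E(F)[\mathrm{tors}]\ll d\log\log d$.
- (David [Da97]) For every $E$, we have $\#E(F)[\mathrm{tors}]\ll(1+h(j(E)))\,d\log 3d$.

So the remaining case is that of non-CM curves of large height. Hindry and Silverman [HS99] asked whether $d\log\log d$ bounds the torsion of all elliptic curves. Theorem 1.1 answers this, up to a factor $d^\epsilon$, for subgroups of the form $(\mathbb Z/N\mathbb Z)^2$. We do not obtain the corresponding bound for cyclic subgroups.

### 1.3. Outline of the proof

Let $D$ be the Galois orbit of a point of $X(N)$ of degree at most $N^{2-\delta}$.

**Step 1** (§2): Distinct points have Néron–Tate pairing at most about $N^{-3}$ times their height. This is Mumford's inequality [Mu65] with a sharp error term. Parent [Pa18] first combined Mumford's inequality with a rank zero quotient, to bound heights on $X_0(p)$.

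**Step 2** (§3): We find linear relations with *positive* coefficients among certain correspondences $C_{m,n}$. Some hold on the whole Jacobian and others on its rational points. They come from a form of the doubling method [GPR87].

**Step 3** (§§4–5): We move within the isogeny class until $D$ meets few of its own Hecke translates, and we show that $D$ has large height. Here it is essential that $D$ is spread over $\varphi(N)$ geometric components.

**Step 4** (§6): The numbers $\langle C_{m,n}D,D\rangle$ are then essentially nonpositive. The relations force their distribution function to have nonnegative differences of every order and to vanish on an initial interval. As in Bernstein's theorem on absolutely monotone functions, it must vanish throughout. A sieve shows that it does not.

### 1.4. Proof of Theorem 1.2

Part b) is Theorem 1.1 applied to $F(E[N])$. It gives the bound in c), because $\varphi(N)\le N$. The lower bounds in a) follow since $X(N)\to X_0(N,N)$ has degree at most $\varphi(N)$.

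By [CS22, Thm. 6.2], a point with $j=0$ on $X_0(N,N)$ has as residue field the ring class field $K(N)$ of $K=\mathbb Q(\sqrt{-3})$. This field has degree $N^{1+o(1)}$, which completes a). By [CS22, Prop. 6.1] there is a curve over $K(N)$ on whose $N$-torsion Galois acts by a scalar character $\chi$, and $\chi^2$ is the cyclotomic character. If $N\equiv3\pmod 4$ is prime, then $\chi$ has odd order over an extension $F$ of degree at most $2$. Hence $F(E[N])=F(\zeta_N)$ with $[F:\mathbb Q]\ll N$. ∎

*Notation.* We write $\sigma_0(m)$ and $\sigma_1(m)$ for the number and the sum of the divisors of $m$, and $m_N$ for the largest divisor of $m$ supported on the primes dividing $N$. The letter $\epsilon$ denotes an arbitrarily small positive number, on which implied constants may depend. For real $a$ we put $a^\pm=\max(\pm a,0)$.

## 2. The Height Pairing on $X(N)$

Let $N\ge3$. The curve $X(N)$ has $\varphi(N)$ geometric components, which are distinguished by the Weil pairing and permuted transitively by Galois. Put $\mathcal J=\operatorname{Pic}^0(X(N)_{/\overline{\mathbb Q}})\otimes\mathbb R$, with its Néron–Tate pairing. By the Manin–Drinfeld theorem, any divisor has a well-defined class in $\mathcal J$, obtained by subtracting cusps on each component. We use one letter for a divisor and its class.

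For a noncuspidal point $x$, let $h(x)$ be the Weil height of $j(x)$ and $h_F(x)$ the stable Faltings height. Recall that $12h_F=h+O(\log(2+h))$, and that an isogeny of degree $k$ changes $h_F$ by at most $\frac12\log k$.

**Theorem 2.1.** *Let $x\neq y$ be noncuspidal points of $X(N)(\overline{\mathbb Q})$.*

*a) We have $\langle x,y\rangle\le CN^{-3}(h(x)+h(y)+\log N)$, with $C$ absolute.*

*b) If $N\ge5$, then $\langle x,x\rangle=2h_F(x)+O(h(x)/N+\log N)$.*

*Proof.* Different components are orthogonal, so we work on one. Let $n\asymp N^3$ be the degree of $j$ on it.

Step 1: We reduce to local estimates. For $p\le\infty$, let $\mu$ be the probability measure on the component over $\mathbb C_p$ that is proportional to hyperbolic area if $p=\infty$, and to the pullback under $j$ of the Gauss point if $p<\infty$. Let $\mathrm{gr}_N$ be its Green function, of mean zero and with singularity $-\log|\cdot|$. For $M\mid N$, summing $\mathrm{gr}_N(x,\cdot)$ over a fiber of $X(N)\to X(M)$ gives $\mathrm{gr}_M$. Moreover
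$$\mathrm{gr}_1(a,b)=-\log|a-b|+u(a)+u(b),$$
where $u=\log^+|j|$ for $p<\infty$, and $u=-\log|\operatorname{Im}(z)^6\Delta(z)|+\text{const}$ for $p=\infty$.

Represent $x$ and $y$ by $x-\frac1nj^*(a)$ and $y-\frac1nj^*(b)$ for general $a,b\in\mathbb Q$. Néron's formula and the product formula give
$$-\langle x,y\rangle=\sum_v\mathrm{gr}_N(x,y)-\tfrac{12}{n}\big(h_F(x)+h_F(y)+O(1)\big),$$
where places carry their usual weights. The same formula computes $\langle x,x\rangle$ if we choose a global local parameter $t$ at $x$ and replace the local terms by
$$\log\|dt\|_{\mathrm{gr}}:=\lim_{y\to x}\big(\mathrm{gr}_N(x,y)+\log|t(y)-t(x)|\big).$$
The Kodaira–Spencer isomorphism $\Omega^1\cong\omega^{\otimes2}$ gives a second norm $\|\cdot\|_F$, with $-\sum_v\log\|dt\|_F=2h_F(x)$.

Put $\lambda(x)=\log^+|j(x)|_p$. Put $\ell_\infty=\log N$, $\ell_p=-\log|Np^2|_p$ for $p\mid6N$, and $\ell_p=0$ otherwise. Since $\sum_p\ell_p\ll\log N$, it suffices to show
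$$\mathrm{gr}_N(x,y)\ge-CN^{-3}\big(\ell_p+\lambda(x)+\lambda(y)\big),\tag{1}$$
$$\log\|dt\|_{\mathrm{gr}}-\log\|dt\|_F\ll\ell_p+\lambda(x)/N.\tag{2}$$

Step 2: We prove (1) for $p<\infty$, without the terms in $\lambda$. By summing over fibers we may assume $12\mid N$. By the minimum principle, $\mathrm{gr}_N$ is bounded below by its minimum on $\operatorname{supp}\mu\times\operatorname{supp}\mu$. If $p\nmid N$, the support is one point and this minimum is $0$.

Suppose $p^k\,\|\,N$ with $k\ge1$. By [KM85, 13.7.6, 13.8.5], the regular model over $\mathbb Z[\zeta_N]$ has reduced special fiber, with components $Z_a$ indexed by $a\in\mathbb P^1(\mathbb Z/p^k\mathbb Z)$. If $a\equiv b$ modulo $p^i$ but not modulo $p^{i+1}$, then $Z_a\cdot Z_b=sp^{2i}$. Here $s\asymp p(N/p^k)^3$ is the number of supersingular points. The measure $\mu$ is uniform on the points corresponding to the $Z_a$. On these points $\mathrm{gr}_N$ is $\log p/\varphi(p^k)$ times the inverse of $-(Z_a\cdot Z_b)$, taken on functions of mean zero.

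For $1\le i\le k$, let $W_i$ be the space of functions of $a\bmod p^i$ with mean zero on each class modulo $p^{i-1}$. It is an eigenspace. Keeping only the pairs $a\equiv b\pmod{p^{i-1}}$ in the quadratic form, we see that the eigenvalue is at least $sp^{2i-2}p^{k-i+1}$. The projector onto $W_i$ has entries of size at most $p^{i-k}$. So the inverse matrix has entries of size at most $kp^{1-2k}/s$, and $\mathrm{gr}_N\ge-CN^{-3}\log p^k$.

Step 3: We prove (2) for $p<\infty$. Suppose $x$ lies in an embedded disc $|t|<\rho$ that avoids $\operatorname{supp}\mu$. Harmonic functions on a disc are constant, so on this disc
$$\mathrm{gr}_N(x,y)=-\log\big(|t(x)-t(y)|/\rho\big)+\gamma$$
for a constant $\gamma$. Step 2 and the sum over a fiber of $j$ give
$$-C\ell_p\le\gamma\le\inf_y\mathrm{gr}_1(j(x),j(y))+C\ell_p .$$

If $|j(x)|>1$, use the disc $|t|<1$ at the cusp, with $t=q^{1/N}$. The infimum is $0$ and $\|dq/q\|_F=1$, which gives (2).

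If $|j(x)|\le1$, let $E_t$, for $|t|<1$, be the universal deformation, centered at the curve $E_0$ underlying $x$. Then $\|dt\|_F=1$. We claim that the disc of radius $\rho=e^{-\ell_p}$ embeds in $X(N)$. This is clear if $p\nmid6N$.

Otherwise, lift $P\in E_0[N]$ to a section $\tilde P$. Then $N\tilde P$ lies in the formal group, with parameter divisible by $t$. For $|t|<|Np^2|$, the point $\tilde P-\exp(N^{-1}\log N\tilde P)$ is $N$-torsion and congruent to $P$ modulo $p^2$. This maps the disc to $X(N)$. If $t_1\ne t_2$ had the same image, we would get an automorphism $\zeta\neq1$ of $E_0\bmod p^2$ fixing the image of $E_0[N]$. Torsion injects modulo $p^2$, so $N$ would divide $\deg(\zeta-1)\le4$. This proves the claim.

Finally, $j(E_t)-j(E_0)$ has Weierstrass degree at most $12$. So the infimum is at most $12\ell_p$, and (2) follows.

Step 4: Let $p=\infty$. As in [JK06], we use the heat kernel $K_t$:
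$$\mathrm{gr}_N(z,w)=2\pi\int_0^\infty\big(K_t(z,w)-V^{-1}\big)\,dt,\qquad V=\pi n/3.$$
Comparison with level one gives $K_1(z,z)\ll1+\lambda(z)$. By Selberg's spectral gap $3/16$, the integral over $t\ge T:=100\log N$ is $O(N^{-10}(1+\lambda(z)+\lambda(w)))$. Since $K_t\ge0$, we get (1).

For (2), take $z$ in the standard fundamental domain, with $y=\operatorname{Im}z$. Write $K_t$ as a sum over $\gamma\in\Gamma(N)$ and integrate up to $T$. As $w\to z$, the identity contributes $-\log(|z-w|/y)+O(1)$, and $\|dz\|_F\asymp y$. The other translations contribute at most
$$\sum_{k\ne0}\tfrac12\log\big(1+4y^2/k^2N^2\big)\le2\pi y/N.$$
Each remaining $\gamma$ has $\operatorname{Im}\gamma z\le y/10$. Its contribution is bounded by a constant times the resolvent kernel with $s(s-1)=1/T$, so it is $\ll(\cosh\operatorname{dist}(z,\gamma z))^{-s}$. The sum of these terms is $\ll y^{1-s}(E(z,s)-y^s)\ll T$, where $E(z,s)$ is the level one Eisenstein series. This proves (2). ∎

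## 3. The Correspondences $C_{m,n}$

### 3.1. Defining the correspondences

Put $G=\mathrm{GL}_2(\mathbb A_f)$, $L=\widehat{\mathbb Z}^2$ and $\mathbf M=M_2(\widehat{\mathbb Z})$. Let $U$ be the principal congruence subgroup of level $N$, and write $|g|$ for the adelic norm of $\det g$. A noncuspidal point of $X(N)$ is a pair $x=(E,\alpha U)$ up to quasi-isogeny, where $\alpha$ identifies $\mathbb A_f^2$ with the rational Tate module of $E$. Having chosen $\alpha$, we put $xg=(E,\alpha gU)$.

For $g\in G$, the lattice $L_g=L+N^{-1}(g-1)L$ contains both $L$ and $gL$. The **type** of $g$ is
$$(m,n)=\big([L_g:L],\,[L_g:gL]\big).$$
It depends only on $UgU$. We have $m/n=|g|$, and $g^{-1}$ has type $(n,m)$. The curves underlying $x$ and $xg$ are related by an isogeny of degree $mn$. Define
$$C_{m,n}x=\sum_{gU\text{ of type }(m,n)}xg.$$
This correspondence is defined over $\mathbb Q$, and its adjoint is $C_{n,m}$. If $\gcd(m,N)=1$, then $C_{m,1}$ is the Hecke operator $T_m$; otherwise $C_{m,1}=0$. Let $\langle b\rangle$ denote multiplication of the level structure by $b\in(\mathbb Z/N\mathbb Z)^\times$.

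The $C_{m,n}$ factor at each prime $r\nmid N$. Summing over all lattices that contain both $L$ and $gL$ gives the local factor
$$\sum_{i,l\ge0}C_{r^i,r^l}\,\mathsf x^i\mathsf y^l=\frac{(1-\mathsf{xy})(1-r\mathsf{xy})}{P(\mathsf x)\,P(\langle r\rangle^{-1}\mathsf y)},\qquad P(\mathsf x)=1-T_r\mathsf x+r\langle r\rangle\mathsf x^2.\tag{3}$$

**Lemma 3.1.** *a) We have $\deg C_{m,n}\ll(mnN)^\epsilon\,mn\gcd(m,n,N^2)$.*

*b) If $g$ has type $(m,n)$ and $xg$ lies on the same component as $x$, then $m\equiv n\pmod N$.*

*Proof.* a) A coset $gU$ is a lattice $L'=gL$ together with a basis $\iota'$ of $N^{-1}L'/L'$. Put $L_1=L+L'$, and let $\iota$ be the given basis of $N^{-1}L/L$. Then $L_g/L_1$ is the image of
$$\iota-\iota':(\mathbb Z/N\mathbb Z)^2\to N^{-1}L_1/L_1.$$
Its order $e$ divides $\gcd(m,n,N^2)$. Given $e$, there are at most $\sigma_1(m/e)\sigma_1(n/e)$ choices for $L'$, and at most $\sigma_1(e)e^2$ for $\iota-\iota'$. Each difference comes from $N^4$ pairs of homomorphisms $(\iota,\iota')$. All of the $\gg N^{4-\epsilon}$ bases $\iota$ give the same degree, so averaging over them proves the bound.

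b) Choose $g_1$ with $g_1L_g=L$, and put $g_2=g_1g$. Then $g_1,g_2\in\mathbf M$ are congruent modulo $N$. Their determinants are $mu_1$ and $nu_2$ with $u_i\in\widehat{\mathbb Z}^\times$. Passing from $x$ to $xg$ raises the Weil pairing to the power $u_2/u_1$. So $u_1\equiv u_2$, and $m\equiv n$. ∎

In particular, $\sum_{mn\le W}\deg C_{m,n}/mn\ll W^{1+\epsilon}N^\epsilon$.

### 3.2. Positive relations

Put $Z=(N/2\pi)^2$ and
$$\beta(t)=t^2\sum_{k\ge1}\sigma_1(k)e^{-kt}=\sum_{l\ge1}\frac1{l^2}\Big(\frac{lt/2}{\sinh(lt/2)}\Big)^2,$$
$$\omega(t)=t\sum_{k\ge1}\frac{\sigma_1(k)}ke^{-kt}=\sum_{l\ge1}\frac1{l^2}\,\frac{lt}{e^{lt}-1}.$$
Both functions decrease strictly from $\zeta(2)$ to $0$ and are $O(e^{-t/2})$. The function $\omega$ is Hölder continuous of exponent $\frac12$. The transformation law of $E_2$ gives $\beta(t)=\zeta(2)-t/2+O(t^2)$.

**Proposition 3.2.** *Let $X,Y>0$ with $XY=Z$, and write $t=m/X+n/Y$. Let $v\in\mathcal J$ be fixed by Galois.*

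*a) For all $\lambda>1$, the operator $\sum_{m,n}t^{-2}\big(\beta(t/\lambda)-\beta(\lambda t)\big)C_{m,n}$ vanishes on $\mathcal J$.*

*b) We have $\sum_{m,n}\dfrac{\omega(t)}{mn}C_{m,n}v=0$.*

*c) If $\eta>0$ and $W\ge N^{2+\eta}$, then $\Big\|\sum_m\dfrac{e^{-m/W}}{m}C_{m,1}v\Big\|\ll_{\eta,A}N^{-A}\|v\|$ for every $A$.*

*Proof.* Step 1: The group $G$ acts unitarily on the direct limit over all levels of the spaces $\mathcal J\otimes\mathbb C$. Let $\varrho(g)$ be translation by $g^{-1}$. This representation is a sum of finite parts of automorphic representations attached to weight two newforms $f$. For $a\in\mathbf M/N\mathbf M$, put
$$\mathcal Z_a(s)=Z^{s/2}\,\Gamma(s)\int_{G\cap(a+N\mathbf M)}|g|^s\varrho(g)\,dg.$$
Define $\mathcal Z_a^\vee$ in the same way, with $\varrho(g^{-1})$.

We apply the local theory of Godement–Jacquet [GJ72, Thm. 3.3] and the functional equation of $L(f,s)$. On the $f$-isotypic part, $\mathcal Z_a(s)$ is $Z^{s/2}\Gamma(s)L(f,s)$ times a finite Dirichlet series with operator coefficients. So it is entire and decays rapidly in vertical strips. The Fourier transform of the characteristic function of $a+N\mathbf M$ is $N^{-4}$ times a character on $N^{-1}\mathbf M$. Hence the functional equation reads
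$$\mathcal Z_a(s)=\varepsilon N^{-2}\sum_{a'}\psi(\operatorname{tr}aa')\,\mathcal Z_{a'}^\vee(2-s),\tag{4}$$
where $|\varepsilon|=1$ and $\psi$ is a primitive additive character modulo $N$.

By Eichler–Shimura, the part of the Jacobian belonging to $f$ and its conjugates is isogenous to a power of $A_f$. If $L(f,1)\neq0$, then $A_f(\mathbb Q)$ is finite by Kato [Ka04, Cor. 14.3]. Hence $\mathcal Z_a(1)v=0$.

Up to a factor $\operatorname{vol}(U)Z^{s/2}\Gamma(s)$, the operator $\mathcal Z_1(s)$ is $\sum C_{m,1}m^{-s}$. Write the sum in c) as a Mellin integral. There is no pole at $s=1$, so we may move the contour far to the left and apply (4). This gives c).

Step 2: Put $\Lambda(s,z)=\sum_a\mathcal Z_a(\bar z)^*\mathcal Z_a(s)$. It is an integral of $|g_1|^s|g_2|^z\varrho(g_2^{-1}g_1)$ over pairs $g_1\equiv g_2\pmod N$ in $\mathbf M$. For fixed $g=g_1^{-1}g_2$, the condition on $g_1$ is $g_1L_g\subseteq L$. Integrating over $g_1$ gives
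$$\Lambda(s,z)=\operatorname{vol}(U)\,Z^{(s+z)/2}\,\Gamma(s)\Gamma(z)\,\zeta(s+z)\zeta(s+z-1)\sum_{m,n}\frac{C_{m,n}}{m^sn^z}.$$

The matrix $(N^{-2}\psi(\operatorname{tr}aa'))$ is unitary. So by (4), $\Lambda(s,z)$ is also the corresponding integral of $|g_1|^{2-s}|g_2|^{2-z}\varrho(g_2g_1^{-1})$. Now fix $g=g_1g_2^{-1}$. The condition is that $g_2$ and $N^{-1}(g-1)g_2$ are integral. By elementary divisors, the left and right denominators of a matrix have the same index. So the same calculation yields
$$\Lambda(s,z)=\Lambda(2-z,2-s).$$

Step 3: By Mellin inversion,
$$\frac1{XY}\sum_{m,n}C_{m,n}\sum_k\sigma_1(k)e^{-k(m/X+n/Y)},$$
as a function of arbitrary $X,Y>0$, is invariant under $(X,Y)\mapsto(Z/Y,Z/X)$. When $XY=Z$, this involution exchanges $(\lambda X,\lambda Y)$ with $(X/\lambda,Y/\lambda)$. That is a).

Since $\Lambda(1,z)v=0$, we also have $\Lambda(s,1)v=0$. So $\Lambda(s,z)v/((s-1)(z-1))$ is entire, and the same invariance holds for
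$$\sum_{m,n}\frac{C_{m,n}v}{mn}\sum_k\frac{\sigma_1(k)}{k^2}e^{-k(m/X+n/Y)}.$$
Evaluate this at $(\lambda X,\lambda Y)$ with $XY=Z$. The result is even in $\log\lambda$, so its derivative at $\lambda=1$ vanishes. That is b). ∎

## 4. Action of Galois on the Isogeny Class

From now on we suppose that Theorem 1.1 is false. Then there are $\delta\in(0,\frac12]$ and arbitrarily large $N_0$ such that $X(N_0)$ has a noncuspidal point of degree at most $N_0^{2-2\delta}$. By [CP15], the underlying curve $E$ has no CM. Implied constants may depend on $\delta$.

Let $\mathcal G$ be the group of automorphisms of the rational Tate module of $E$ of the form $\psi\circ\sigma$, where $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ and $\psi:E^\sigma\to E$ is a quasi-isogeny. It contains $\mathbb Q^\times$ times the Galois image of $E$ with finite index. So $\mathcal G^1=\{g\in\mathcal G:|g|=1\}$ is a compact normal subgroup.

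For a lattice $L'$ and $M\in\mathbb Z^+$, let $U(L',M)$ be the group of automorphisms of $L'$ that are trivial on $L'/ML'$. Put
$$w(L',M)=[\mathcal G^1:\mathcal G^1\cap U(L',M)].$$
If $M\ge3$, a point of $X(M)$ attached to $L'$ has degree $\kappa\,w(L',M)$. Here $2\kappa$ is $[\mathcal G:\mathbb Q^\times\mathcal G^1]$ times the number of conjugates of the isogeny class of $E$.

**Lemma 4.1.** *There are arbitrarily large $N$ and non-CM points $x\in X(N)$, of degree $d$ and height $h=h(x)$, with the following properties. Here $L$ is the Tate module of $x$.*

*(i) We have $d\le N^{2-\delta}$ and $h\ge N^{\delta/2}$.*

*(ii) We have $w(L,N)\le(N/M)^{2-\delta}w(L',M)$ for all $L'$ and all $M\le N$.*

*(iii) There is a $\mathcal G^1$-stable lattice $L_c\supseteq L$ with $L_c/L$ cyclic of order dividing $N$.*

*(iv) If $r\nmid N$, $g\in\mathcal G$ and $\operatorname{ord}_r|g|$ is even, then $gL_r$ is homothetic to $L_r$.*

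*Proof.* Choose $(L,N)$ with $N\le N_0$ minimizing $w(L,N)/N^{2-\delta}$. Then (ii) holds, and $\kappa w(L,N)\le N^{2-\delta}N_0^{-\delta}$. So $N$ is large and $d\le N^{2-\delta}$. David's theorem gives the rest of (i).

As in [El04], for each prime $p$ the group $\mathcal G$ has finite orbits on the tree of $\mathrm{PGL}_2(\mathbb Q_p)$. So it stabilizes a vertex or an edge. Let $c_p$ be that vertex or an endpoint of that edge, taking $c_p=L_p$ for almost all $p$. Elements of $\mathcal G$ with $\operatorname{ord}_p|g|$ even fix $c_p$.

Let $p^k\,\|\,N$, with $k\ge0$. Suppose $L_p$ is at distance $i>k$ from $c_p$. In a suitable basis of $c_p$, every $g\in\mathcal G^1\cap U(L,N)$ satisfies
$$g-1\in\begin{pmatrix}p^k\mathbb Z_p&\mathbb Z_p\\p^{k+i}\mathbb Z_p&p^k\mathbb Z_p\end{pmatrix}.$$
Thus $g$ is also trivial modulo $p^k$ on the lattice at distance $k$ from $c_p$ in the direction of $L_p$. Replacing $L_p$ by that lattice does not increase $w$. After these replacements (iii) and (iv) hold. ∎

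Fix such an $x$, use it to regard $\mathcal G$ as a subgroup of $G$, and let $D$ be the sum of its conjugates. Then $xg$ lies in $D$ if and only if $g\in\mathcal GU$. Also $xg=xg'$ if and only if $g'\in\mathbb Q^\times gU$.

**Lemma 4.2.** *Let $g\in\mathcal G^1$ have type $(m,m)$. Put $L_1=L+gL$ and $M=N/\gcd(m,N)$.*

*a) The lattice $L_1$ lies between $L$ and $L_c$, and $U(L_1,M)$ contains both $g$ and $U$.*

*b) At most $\sigma_0(m)m^{2-\delta}$ cosets in $\mathcal G^1U/U$ have type $(m,m)$.*

*Proof.* a) We have $gL\subseteq L_c$, so $L_1=L+eL_c$ for some $e\in\mathbb Z^+$. Then $gL_1=gL+eL_c\subseteq L_1$. The index $m_1=[L_1:L]$ divides $\gcd(m,N)$, which gives $U\subseteq U(L_1,M)$. Finally,
$$(g-1)\tfrac mNL_1\subseteq\tfrac m{m_1}(g-1)\tfrac1NL\subseteq\tfrac m{m_1}L_g\subseteq L_1.$$
Together with $(g-1)L_1\subseteq L_1$, this shows $g\in U(L_1,M)$.

b) The divisor $m_1$ of $m$ determines $L_1$. For each choice there are at most $w(L,N)/w(L_1,M)\le m^{2-\delta}$ cosets. ∎

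For a sum $T$ of double cosets, let $\chi(T)$ be the number of points of $Tx$ that lie in $D$, counted with multiplicity.

Let $\Gamma$ be the set of squarefree integers that represent, modulo squares, the prime-to-$N$ part of $|g|$ for some $g\in\mathcal G$. It is an $\mathbb F_2$-vector space with at most $d$ elements. Call a prime **good** if it divides neither $N$ nor any element of $\Gamma$ that is at most $N^3$. Those elements lie in the span of $O(\log N)$ of them, so only $O(\log^2N)$ primes are not good.

**Lemma 4.3.** *a) Uniformly in $b$, we have $\sum_{m,n}\chi(\langle b\rangle C_{m,n})(mn)^{-1+\delta/4}\ll N^\epsilon$.*

*b) Let $R$ be a product of distinct good primes, with $\gcd(R,mn)=1$ and $Rmn\le N^3$. If $T$ is supported at the primes dividing $R$, then only the scalar double cosets in $T$ contribute to $\chi(T\langle b\rangle C_{m,n})$.*

*Proof.* a) The cosets counted by $\chi(\langle b\rangle C_{m,n})$ all have $|g|=m/n$. So they lie in one $\mathcal G^1$-orbit $\mathcal O'$, which is a left translate of $\mathcal O=\mathcal G^1U/U$. We claim that
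$$\chi(\langle b\rangle C_{m,n})\ll(m_Nn_N)^{1-\delta/2+\epsilon}.$$
By (iii), each orbit projects injectively to the primes dividing $N$. We work at those primes only, so we may assume $m=m_N$ and $n=n_N$.

For a lattice $L''$ and a homomorphism $\iota:N^{-1}L/L\to\mathbb A_f^2/L''$, let $f_{\mathcal O,m}(L'',\iota)$ count the $gU\in\mathcal O$ such that $gL$ has index $m$ in $L''$ and $g$ induces $\iota$. Two cosets $gU$ and $g'U$ give the same $\iota$ exactly when $L''\supseteq gL_{g^{-1}g'}$. Therefore
$$\sum f_{\mathcal O,m}f_{\mathcal O',n}\ge\#\mathcal O\cdot\chi(\langle b\rangle C_{m,n}),$$
while Lemma 4.2b) gives
$$\sum f_{\mathcal O,m}^2\le\#\mathcal O\sum_{k\mid m}\sigma_1(k)\sigma_0(m/k)(m/k)^{2-\delta}\ll\#\mathcal O\cdot m^{2-\delta+\epsilon}.$$
The same bound holds for $\mathcal O'$. The claim follows by Cauchy–Schwarz.

The sum over $m_N$ and $n_N$ now contributes $O(N^\epsilon)$. The prime-to-$N$ part of $mn$ must be a square times an element of $\Gamma$, so the rest of the sum is $\ll\sum_{\gamma\in\Gamma}\gamma^{-3/4}$. By row reduction there is a set $\Pi$ of $O(\log N)$ primes such that each $\gamma\in\Gamma$ is determined by the primes of $\Pi$ dividing it. So the last sum is at most $\prod_{p\in\Pi}(1+p^{-3/4})\ll N^\epsilon$.

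b) A contributing term gives $g\in\mathcal G$ whose class in $\Gamma$ is at most $Rmn\le N^3$. So $\operatorname{ord}_r|g|$ is even for all $r\mid R$, and (iv) applies. ∎

## 5. The Height of the Galois Orbit

By Theorem 2.1b) and Lemma 4.1(i), we have $\langle x,x\rangle\sim h/6$. A point isogenous to a conjugate of $x$ in degree $N^{O(1)}$ has height $O(h)$. So two distinct such points have pairing at most $ChN^{-3}$.

**Proposition 5.1.** *We have $\langle D,D\rangle\gg dh$.*

*Proof.* We have $\langle D,D\rangle=d\langle x,D\rangle$. It suffices to show that $\sum\langle x,y\rangle\ge-o(h)$, where $y\neq x$ runs over the points of $D$ on the component of $x$. There are at most $d/\varphi(N)\ll N^{1-\delta+\epsilon}$ such points.

Case 1: Suppose $y=xg$ for some $g$ of type $(m,n)$ with $m+n\le N^{1-\delta/2}$. Lemma 3.1b) forces $m=n$, so we may take $g\in\mathcal G^1$. By Lemma 4.2a), $x$ and $y$ have the same image under the degeneracy map $\pi:X(N)\to X(M)$ attached to $(L_1,M)$. Here $M\ge N^{\delta/2}$, and at most $\sigma_0(N)^2$ maps $\pi$ occur.

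On the component of $x$, the fiber of $\pi$ through $x$ has $O(N^3/M^3)$ points. The projection formula and Theorem 2.1b) give
$$\sum_{\pi(y)=\pi(x),\ y\ne x}\langle x,y\rangle=\langle\pi(x),\pi(x)\rangle-\langle x,x\rangle=O(h/M+\log N).$$
Each term is at most $ChN^{-3}$, so every subsum is at least $-O(h/M+\log N)$. Thus the points of Case 1 contribute at least $-o(h)$ in total.

Case 2: Let $y$ be any other point. Proposition 3.2a), with $X=Y$ and $\lambda=2$, gives a relation $\sum c_{m,n}C_{m,n}=0$ in which
$$c_{1,1}=1,\qquad0\le c_{m,n}\ll\frac{e^{-(m+n)/N}}{m+n}.$$
Hence
$$-\langle x,y\rangle=\sum_{(m,n)\ne(1,1)}c_{m,n}\langle C_{m,n}x,y\rangle.$$
Since $\|C_{m,n}\|\le\deg C_{m,n}$, the terms with $m+n>N^{1+\epsilon}$ contribute $O(h/N)$. Only terms with $m\equiv n\pmod N$ are nonzero. By Lemma 3.1a), the points of $C_{m,n}x$ other than $y$ contribute in total at most
$$ChN^{-3}\sum_{\substack{m\equiv n\ (N)\\m+n\le N^{1+\epsilon}}}\frac{\deg C_{m,n}}{m+n}\ll hN^{-1+O(\epsilon)}.$$

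Each occurrence of $y$ itself contributes $O(hN^{-1+\delta/2})$. These occurrences are the cosets $qg_0U$ for a fixed $g_0$ and $q\in\mathbb Q^\times$, and the ratio $m/n$ determines $\pm q$. So at most two have $m=n$. For the others, $mn=n_0k^2$ with $n_0$ fixed, and $m-n=iN$ with $0<|i|\le N^\epsilon$. For each $i$, the equation
$$(m+n)^2-4n_0k^2=(iN)^2$$
has $O(N^\epsilon)$ solutions in our range, by the divisor bound in $\mathbb Q(\sqrt{n_0})$.

Altogether $\langle x,y\rangle\ge-O(hN^{-1+\delta/2+O(\epsilon)})$. Summing over $y$ gives at least $-o(h)$. ∎

Put $B(T)=\langle TD,D\rangle/\langle D,D\rangle$. For effective $T$ we have $|B(T)|\le\deg T$.

**Corollary 5.2.** *Let $T$ be an effective sum of double cosets whose isogenies have degree $N^{O(1)}$. For large $N$,*
$$B(T)\le\chi(T)+N^{-2-\delta/2}\deg T.$$

*Proof.* Write $TD=\chi(T)D+D'$, with $D'$ effective and disjoint from $D$. Both $D$ and $D'$ are spread equally over the components. So
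$$\langle D',D\rangle\le\frac{d^2\deg T}{\varphi(N)}\cdot\frac{Ch}{N^3}.$$
Now divide by $\langle D,D\rangle\gg dh$ and use $d\le N^{2-\delta}$. ∎

## 6. Proof of Theorem 1.1

Put $c=\delta/20$ and $\theta=c/8$. Fix $k\in\mathbb Z^+$ and $\eta>0$. Let $R\le N^c$ be a product of $k$ distinct good primes in an interval $[\rho,2\rho]$ with $\rho\ge N^\eta$. Implied constants may depend on $k$ and $\eta$.

A quantity is **negligible** if it is $O(N^{-\eta'})$ for some fixed $\eta'>0$, uniformly in the parameters $b$ and $X$ below. We write $\approx$ for equality up to a negligible error.

### 6.1. Two families of arrays

For $Q\mid R$ and $b\in(\mathbb Z/N\mathbb Z)^\times$, put
$$a_{Q,b}(m,n)=\frac{B(T_Q\langle b\rangle C_{m,n})}{mn}.$$
For each prime $r\mid R$ we use four commuting operators on such families:

- $\mathsf e_r$ replaces the index $Q$ by $rQ$;
- $\mathsf t_r$ replaces $b$ by $rb$;
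- $S_r$ replaces $m$ by $m/r$, and $S_r'$ replaces $n$ by $n/r$, with value $0$ at nonintegers.

Define
$$\nu_{Q,b}=\prod_{r\mid Q}(\mathsf e_r-\mathsf t_rS_r-S_r')\,a_{1,b},\qquad\text{so that}\qquad a_{Q,b}=\prod_{r\mid Q}(\mathsf e_r+\mathsf t_rS_r+S_r')\,\nu_{1,b}.$$

**Lemma 6.1.** *a) For $W\ge1$ we have*
$$\sum_{W\le mn\le N^{2+7c}}a^+_{Q,b}(m,n)\ll N^\epsilon\min(1,Q/W)^{\delta/4}+N^{-c}.$$

*b) The sum of $|a_{Q,b}|$ over $mn\le N^{2+4c}$ is $O(N^\epsilon)$, and its sum over $N^{2-4c}<mn\le N^{2+4c}$ is negligible. The same holds for $\nu_{Q,b}$, with $N^{2-3c}$ in place of $N^{2-4c}$.*

*c) If $Q>1$, the sum of $\nu_{Q,b}^+$ over $mn\le N^2$ is negligible.*

*Proof.* a) Apply Corollary 5.2. By Lemma 3.1a), the degree terms sum to $O(N^{-c})$. The product $T_rC_{r^i,r^l}$ contains a scalar only if one of $i,l$ is zero and the other is odd, and then it contains $r+1$ scalar terms. So Lemma 4.3 gives
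$$\sum_{mn\le N^{2+7c}}\chi(T_Q\langle b\rangle C_{m,n})(mn)^{-1+\gamma}\ll N^\epsilon Q^\gamma$$
for $\gamma=0$ and for $\gamma=\delta/4$. This proves a).

b) Proposition 3.2a) with $\lambda=N^{3c}$ gives $\sum a_{Q,b}(m,n)V(m,n)=0$, where
$$V(m,n)=\frac{mn}{Zt^2}\big(\beta(t/\lambda)-\beta(\lambda t)\big)\ge0.$$
Since $t\ge2\sqrt{mn/Z}$, we have $V\ll\min(1,\lambda\sqrt{mn/Z})$. For the same reason, the terms with $mn>N^{2+7c}$ are negligible. By a), $\sum a_{Q,b}^+V$ is negligible, and therefore so is $\sum a^-_{Q,b}V$.

If $N^{2-4c}<mn\le N^{2+4c}$ and $X\asymp\sqrt{Zm/n}$, then $V(m,n)\gg1$. Summing over $O(\log N)$ dyadic values of $X$ proves the second assertion. The same argument with Proposition 3.2b) bounds the sum over $mn\le N^2$ by $O(N^\epsilon)$. Finally, $\nu_{Q,b}$ is a signed sum of boundedly many arrays $a_{Q',b'}$, each shifted by a factor of at most $N^c$.

c) Put $\mathsf y'=\langle r\rangle^{-1}\mathsf y$. Taking the divided difference of $1/P(\mathsf x)=\sum T_{r^i}\mathsf x^i$ gives
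$$\frac{T_r-r\langle r\rangle\mathsf x-r\mathsf y}{P(\mathsf x)P(\mathsf y')}=\sum_{i,l\ge0}T_{r^{i+l+1}}\,\mathsf x^i\mathsf y'^{\,l}.$$
On our arrays, multiplication by $r\mathsf x$ and $r\mathsf y$ acts as $S_r$ and $S_r'$. So (3) yields
$$\nu_{Q,b}=\prod_{r\mid Q}(1-r^{-2}S_rS_r')(1-r^{-1}S_rS_r')\,\nu',$$
where
$$\nu'(m,n)=\frac1{mn}\,B\big(T_{Qm_Qn_Q}\langle b/n_Q\rangle C_{m/m_Q,\,n/n_Q}\big).$$
Invert the product and use b). It follows that $\nu_{Q,b}-\nu'$ has $\ell^1$-norm $O(N^\epsilon/\rho)$ on $mn\le N^2$.

The correspondences defining $\nu'$ are effective, so Corollary 5.2 applies, and again the degree terms are negligible. The operator $T_{Qm_Qn_Q}$ contains a scalar only if its index is a square, and then only one. This requires $Q\mid m_Qn_Q$. By Lemma 4.3, the terms in $\chi$ therefore sum to $O(N^\epsilon/Q)$. ∎

### 6.2. The distribution function

Put $\bar\omega=\omega(0)-\omega$. For $X>0$ define
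$$\phi_{Q,b}(X)=\sum_{mn\le N^2}\nu^-_{Q,b}(m,n)\,\omega(m/X),\qquad\psi_{Q,b}(X)=\sum_{mn\le N^2}\nu^-_{Q,b}(m,n)\,\bar\omega(nX/Z).$$
These functions are nonnegative and nondecreasing. Roughly, they measure the negative mass with $m\le X$ and with $n\ge Z/X$ respectively. Put
$$\Psi(X)=\max_b\psi_{1,b}(X),$$
which does not depend on $R$. Let $\mathsf s_r$ replace $X$ by $rX$, and put
$$\Delta_r=(\mathsf s_r-1)(1+\mathsf t_r\mathsf s_r^{-1}).$$

**Lemma 6.2.** *Let $1<Q\mid R$ and $XQ\le N^{2-\theta}$. The following hold up to negligible errors.*

*a) $\phi_{Q,b}(X)=\prod_{r\mid Q}(\mathsf e_r+\Delta_r)\,\psi_{1,b}(X)$.*

*b) $\phi_{Q,b}(X)\ll\Psi(XQ)$.*

*c) $\prod_{r\mid Q}\Delta_r\,\psi_{1,b}(X)=\phi_{Q,b}(X)+O(\Psi(XN^{-c}))$.*

*Proof.* a) Let $\phi'$ and $\psi'$ be defined like $\phi$ and $\psi$, but with $-\nu$ in place of $\nu^-$. If $mn\le N^{2-3c}$ and $XY=Z$, then one of $m/X$ and $n/Y$ is at most $N^{-c}$. Hence
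$$\omega(m/X+n/Y)=\omega(m/X)-\bar\omega(nX/Z)+O(N^{-c/2}).$$
By Proposition 3.2b) and Lemma 6.1b), for all $X>0$ and all $Q\mid R$,
$$\sum_{mn\le N^2}a_{Q,b}(m,n)\big(\omega(m/X)-\bar\omega(nX/Z)\big)\approx0.$$
Express $a_{Q,b}$ in terms of $\nu$. The shifts move the cutoff $N^2$ only within the range where the mass is negligible. So, with $A_r=\mathsf t_r\mathsf s_r^{-1}+1$,
$$\prod_{r\mid Q}(\mathsf e_r+A_r)\,\phi'_{1,b}\approx\prod_{r\mid Q}(\mathsf e_r+\mathsf t_r+\mathsf s_r)\,\psi'_{1,b}.$$
Expand $\prod\mathsf e_r=\prod((\mathsf e_r+A_r)-A_r)$, and note that $\mathsf t_r+\mathsf s_r-A_r=\Delta_r$. This gives a) for $\phi'$ and $\psi'$.

For indices $Q>1$, we have $\phi'\approx\phi$ and $\psi'\approx\psi$ by Lemma 6.1c). For $X\le N^{2-\theta}$ we also have $\psi'_{1,b}(X)\approx\psi_{1,b}(X)$. Indeed, $\bar\omega(nX/Z)$ is negligible for $n\le N^{\theta/2}$, and Lemma 6.1a) handles larger $n$.

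b) If $mn\le N^{2-3c}$, then either $nX/Z\le N^{-c/2}$ or $m\ll XN^{-5c/2}$. So, up to a negligible error,
$$\psi_{Q,b}(X)\le\phi_{Q,b}(XN^{-2c}).\tag{5}$$
Put $\Phi(X)=\max_{Q>1,\,b}\phi_{Q,b}(X/Q)$. By a), (5) and monotonicity,
$$\Phi(X)\ll\Psi(X)+\Phi(XN^{-2c})$$
up to a negligible error. Since $\Phi(X)$ is negligible for $X\le N^{-c}$, a bounded number of iterations proves b).

c) Expand the product in a). The term with no factor $\mathsf e_r$ is the left side of c). Every other term is $\ll\max_{b'}\psi_{Q_0,b'}(XQ/Q_0)$ for some $1<Q_0\mid Q$. By (5) and b), this is $\ll\Psi(XQN^{-2c})\le\Psi(XN^{-c})$. ∎

### 6.3. The contradiction

Put $\Psi_i=\Psi(N^{2-i\theta})$, a nonincreasing sequence in $i$.

**Proposition 6.3.** *As $N\to\infty$ through the levels of Lemma 4.1, the following hold.*

*a) $\Psi_1\gg1$.*

*b) $\Psi_1\ll\Psi_8+o(1)$.*

*c) For each fixed $k$ and $i\ge8$, we have $\Psi_i\le2^{2-k}\Psi_{i-7}+O_k(\Psi_{i+1})+o(1)$.*

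*Proof.* a) With $\mu$ the Möbius function, put
$$\xi(m)=1-\Big(1-\sum_{e\mid m,\ e\le N^\theta}\mu(e)\Big)^2.$$
Then $\xi(1)=1$, and $\xi(m)=0$ for $1<m\le N^\theta$. For all $m$ we have $\xi(m)\le1$ and $\xi(m)\ll m^\epsilon$. Moreover $\xi$ is a combination, with coefficients $N^{O(1)}$, of the indicator functions of $e\mid m$ for squarefree $e\le N^{2\theta}$.

For such $e$ prime to $N$, the Hecke relations give
$$\sum_{e\mid m}\frac{C_{m,1}}{m^s}=e^{-s}\prod_{p\mid e}\big(T_p-p^{1-s}\langle p\rangle\big)\sum_m\frac{C_{m,1}}{m^s}.$$
Take $W=N^{2+c}$, so that $W/e^2\ge N^{2+c/2}$. Then Proposition 3.2c) yields
$$\sum_m\xi(m)\exp(-m/W)\,a_{1,1}(m,1)\approx0.$$
The term $m=1$ is $\approx1$. By Lemma 6.1, the terms with $m>N^2$ are negligible, and so are the terms with $m>N^\theta$ and $a_{1,1}(m,1)>0$. Since $\xi\le1$, we conclude that
$$\sum_{N^\theta<m\le N^2}a^-_{1,1}(m,1)\ge1-o(1).$$
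As $a_{1,1}(m,1)=a_{1,1}(1,m)$, this gives $\Psi_1\ge\bar\omega(1)-o(1)$.

b) Take $R=r$, a good prime in $[N^c/2,N^c]$, and $X=N^{2-\theta}/r\le N^{2-8\theta}$. By monotonicity,
$$\Delta_r\psi_{1,b}(X)\ge\psi_{1,b}(N^{2-\theta})-\Psi_8.$$
By Lemma 6.1b), all but a negligible part of the mass of $\nu_{r,b}$ has $m\le N^{2-3c}$. So Lemma 6.2b) gives, up to negligible errors,
$$\phi_{r,b}(X)\le\phi_{r,b}(N^{2-2c})\ll\Psi(N^{2-c})=\Psi_8.$$
Now apply Lemma 6.2c).

c) Take $\rho=N^{\theta/k}$ and $X=N^{2-i\theta}$. Fix $b$, write $\phi=\phi_{R,b}$, and put
$$H=\prod_{r\mid R}(1+\mathsf t_r\mathsf s_r^{-1})\,\psi_{1,b}.$$
Then $\psi_{1,b}\le H\le2^k\Psi$. Let $\mathcal E$ denote any quantity of the form $O_k(\Psi_{i+1})+o(1)$. For $Y\le XN^{7\theta}$, Lemma 6.2c) gives
$$\prod_{r\mid R}(1-\mathsf s_r^{-1})\,H(Y)=\phi(Y/R)+\mathcal E.$$
Apply $\prod_r(1+\mathsf s_r^{-1}+\dots+\mathsf s_r^{1-8k})$. Since $Y/r^{8k}\le XN^{-\theta}$, we obtain
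$$H(Y)=\sum_e\phi(Y/eR)+\mathcal E,\tag{6}$$
where $e$ runs over the products of primes of $R$ with all exponents less than $8k$.

First take $Y=X$. If $e$ has at least $k$ prime factors, then $e\ge N^\theta$, and its term is $\mathcal E$ by Lemma 6.2b). Therefore
$$H(X)\le\sum_{l<k}\binom{l+k-1}{k-1}\,\phi(X/\rho^lR)+\mathcal E.$$

Next take $Y=XN^{7\theta}$, and keep only the $e$ with $l+6k$ prime factors for some $l<k$. For large $N$ these satisfy $e\le\rho^lN^{7\theta}$. Since $\phi$ is nonnegative and nondecreasing,
$$H(XN^{7\theta})\ge\sum_{l<k}\binom{l+7k-1}{k-1}\,\phi(X/\rho^lR)+\mathcal E.$$
Each binomial coefficient here is at least $4^{k-1}$ times the corresponding one above. Hence
$$\psi_{1,b}(X)\le H(X)\le4^{1-k}H(XN^{7\theta})+\mathcal E\le2^{2-k}\Psi_{i-7}+\mathcal E.\qquad∎$$

We can now finish. If $i\theta\ge2$, then $\Psi_i$ is negligible by Lemma 6.1b), so $\Psi_i/\Psi_1\to0$ by Proposition 6.3a). Suppose that $i\ge8$ and $\Psi_{i+1}/\Psi_1\to0$. Then Proposition 6.3c) gives
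$$\limsup\Psi_i/\Psi_1\le2^{2-k}$$
for every $k$, so $\Psi_i/\Psi_1\to0$. By descending induction $\Psi_8/\Psi_1\to0$, which contradicts Proposition 6.3b). This proves Theorem 1.1. ∎
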